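\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\ND}{\operatorname{ND}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cE}{\mathcal E}
\newcommand{\vre}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}

\begin{document}
\title[Uniform dimension drop]{A dichotomy for the dimension of the set of non-dense orbits on homogeneous spaces}
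\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37A17, 37A25; Secondary: 11J13, 37C85.}

\begin{abstract}
Let $X=G/\Gamma$, where $\Gamma$ is an irreducible lattice in a linear semisimple Lie group $G$ without compact factors, and let $F$ be a subgroup or a compactly generated subsemigroup of $G$. The Dimension Drop Conjecture concerns the points whose $F$-orbit misses one given open set. We determine when the drop is bounded below independently of the open set. The set of all points with non-dense $F$-orbit has full Hausdorff dimension if $F$ has at most linear growth, and less than full dimension in every other case. In the second case, orbits outside a set of positive codimension become dense at an explicit rate, and all singular invariant measures are carried by a single set of positive codimension. The only dynamical input is exponential mixing, so the upper bound also applies to subsets of $G$ with no algebraic structure. We give an application to improving Dirichlet's theorem for a family of weights.
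\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma$ be a lattice in a Lie group $G$, let $X=G/\Gamma$, and let $\mu$ be the invariant probability measure on $X$. For $F\subset G$ and a non-empty open set $U\subset X$ put
\[
E(F,U):=\{x\in X: gx\notin U\ \ \forall\, g\in F\},\qquad \ND(F):=\bigcup_U E(F,U).
\]
Thus $\ND(F)$ is the set of points whose $F$-orbit is not dense. We write $\dim$ and $\codim$ for Hausdorff dimension and codimension.

Mirzakhani asked whether $E(F,U)$ must have positive codimension when $F$ is a semigroup acting ergodically. This is known as the Dimension Drop Conjecture. Kleinbock and Mirzadeh proved it for the standard diagonal flows on the space of lattices \cite{KMi2}, and later for diagonalizable flows on irreducible quotients of semisimple groups \cite{KMi3}. Their lower bounds for the codimension tend to zero as $U$ shrinks, and so they say nothing about $\ND(F)$.

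This paper is about the next question: \emph{for which $F$ is the drop uniform in $U$, so that $\dim \ND(F)<\dim X$?} Margulis \cite{Ma} conjectured, for connected groups generated by $\R$-split elements, that irregular orbit closures come only from actions of one-parameter groups. In its literal form that conjecture is false \cite{Mau}, but it suggests that $\ND(F)$ should be large only when $F$ is essentially one-dimensional. The following cases are understood.
\begin{itemize}
\item If $F$ is a one-parameter group which is not \emph{quasiunipotent} (some $\Ad g$ has an eigenvalue off the unit circle), then $\ND(F)$ has full dimension \cite{KM1,K}. See \cite{AGK,W} for winning properties, and \cite{KN} for certain subsets of $G$ resembling rays.
\item If $F$ is generated by unipotent one-parameter subgroups \cite{R}, or is compactly generated with semisimple Zariski closure without compact factors \cite{BQ}, then all orbit closures are homogeneous.
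\item If $F$ is diagonalizable of rank at least two, invariant measures of large or positive entropy have been classified in many cases \cite{EK1,EK2,L,EKL}. This bounds the dimension of compact invariant sets. For example, the bounded orbits of the full diagonal group in $\SL_d(\R)/\SL_d(\Z)$, $d\ge3$, fill a set of dimension $d-1$ \cite{EKL}.
\end{itemize}
The last group of results is the closest to ours. It works through invariant measures of diagonalizable actions, so escape of mass and Jordan blocks are both obstacles to it.

From now on $G\subset\SL_d(\R)$ is a connected semisimple Lie group without compact factors, $\fg=\Lie(G)$, and $\Gamma$ is an irreducible lattice, uniform or not. We fix a right-invariant Riemannian metric `$\dist$' on $G$, use the induced metric on $X$, and let $B(r)\subset G$ be the open ball of radius $r$ around $e$. For $F\subset G$ define the \emph{growth function}
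\[
N_F(T):=\text{the largest size of a $1$-separated subset of }F\cap B(T).
\]
Our main result is that this function decides the question.

\begin{thm}\label{main}
Let $F$ be a subgroup or a compactly generated subsemigroup of $G$.
\begin{enumerate}
\item If $N_F(T)=O(T)$, then $\dim\ND(F)=\dim X$.
\item Otherwise $\dim\ND(F)<\dim X$.
\end{enumerate}
The first case occurs exactly when $F\subset Q\{g^n:n\in\Z\}$, where $Q\subset G$ is compact and $g$ is either trivial or not quasiunipotent.
\end{thm}

For instance, (2) holds for every $F$ containing two commuting elements with independent hyperbolic parts, whatever their unipotent and elliptic parts are. For semigroups the answer is sensitive to the direction of time. If a diagonal matrix $a\in\SL_2(\R)$ normalizes a unipotent group containing $u\ne e$, the semigroup generated by $a$ and $au$ falls under (2) when conjugation by $a$ expands $u$, and under (1) when it contracts $u$.

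Part (2) comes from an effective statement about arbitrary subsets. Call $F\subset G$ \emph{abundant} if, for some $c_0,D>0$, at least one of the following holds.
\begin{itemize}
\item[(A1)] $N_F(T)\ge e^{c_0T}$ for all large $T$.
\item[(A2)] There is a non-trivial $\R$-diagonalizable one-parameter subgroup $\{a_t\}$ such that, for all large integers $t$, the set $F\cap B(D\log t)a_t$ contains a $1$-separated subset with at least $t^{c_0}$ elements.
\item[(A3)] There are a two-dimensional $\R$-diagonalizable subalgebra $\fa\subset\fg$ and a non-empty open cone in $\fa$ such that $F$ meets $B(D\log\|v\|)\exp(v)$ for all sufficiently long vectors $v$ in the cone.
\end{itemize}
Condition (A3) allows each element of a diagonal cone to be multiplied on the left by an arbitrary matrix of polynomial size. Such a set generally has no useful invariant measures.

\begin{thm}\label{effective}
Let $F\subset G$ be abundant. Then there exist $c>0$ and a Borel set $\cE\subset X$ with $\codim\cE\ge c$ such that the following holds. For every $x\notin\cE$, every compact $Q\subset X$ and all large $T$, each ball of radius $T^{-c}$ centered in $Q$ contains a point $gx$ with $g\in F\cap B(T)$. Moreover, the packing dimension of $\ND(F)$ is at most $\dim X-c$.
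\end{thm}

The proof also gives a counterpart, in terms of dimension, of the high entropy theorems of Einsiedler and Katok \cite{EK1,EK2}. It needs no assumption on the roots or on diagonalizability.

\begin{cor}\label{measures}
Let $F$ be a subgroup of $G$ for which $N_F(T)=O(T)$ fails. Then there is a Borel subset of $X$ of positive codimension which has full measure for every $F$-invariant probability measure singular with respect to $\mu$.
\end{cor}

We now turn to Diophantine approximation. A \emph{weight} is a vector $\mathbf w=(i_1,\dots,i_m,j_1,\dots,j_n)$ with positive entries and $\sum i_k=\sum j_l=1$. Say that a real $m\times n$ matrix $s$ is \emph{uniformly Dirichlet improvable} on a set $\mathcal W$ of weights if there are $\vre<1$ and $N_0$ such that, for all $\mathbf w\in\mathcal W$ and $N\ge N_0$, the system
\begin{equation}\label{dir}
|(s\mathbf q-\mathbf p)_k|\le\vre N^{-i_k}\ \ (k\le m),\qquad |q_l|\le \vre N^{j_l}\ \ (l\le n)
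\end{equation}
has a non-zero integer solution $(\mathbf p,\mathbf q)$. Suppose that $\mathcal W$ consists of the equal weights alone. Then these matrices include the badly approximable ones and form a set of full dimension \cite{DS,S}, although the dimension drops for each fixed $\vre$ \cite{KMi2}. For a continuum of weights the drop does not degenerate as $\vre\to1$.

\begin{thm}\label{dirichlet}
If $\mathcal W$ contains a line segment of positive length, then the set of matrices uniformly Dirichlet improvable on $\mathcal W$ has dimension less than $mn$.
\end{thm}

The paper is organized as follows. In \S\ref{mixing} we derive a large deviation bound from exponential mixing. In \S\ref{estimate} we prove the main measure estimate. Its central case is (A3), where we move along the kernel of a root, an idea that goes back to Katok and Spatzier \cite{KaS}. The product structure of leafwise measures used in \cite{EK1,L} is replaced here by a union bound over small sets of digits, in the spirit of the counting method of Kleitman and Winston \cite{KW}. In \S\ref{structure} we describe the semigroups that are not abundant, and in \S\ref{full} we show that they have many non-dense orbits. The results above are deduced in \S\ref{proofs}, and \S\ref{remarks} lists what remains open.

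Throughout, $A\ll B$ means $A\le CB$. Here $C$ is a constant which may change from line to line, and which does not depend on $T$, on the test function, or on the point of $X$.

\section{A large deviation bound}\label{mixing}

We use three standard properties of the metric. For $g\in G$ and $r\ge0$,
\begin{gather}
C^{-1}\dist(g,e)-C\le\log\|g\|\le C\dist(g,e),\label{norm}\\
\text{a $1$-separated subset of $B(r)g$ has at most $e^{C(r+1)}$ elements,}\label{packing}\\
\text{the map $x\mapsto gx$ is $e^{C\dist(g,e)}$-Lipschitz on $X$.}\label{lip}
\end{gather}
In particular, for fixed $\delta>0$, a $\delta$-separated set contains a $1$-separated subset of comparable size.

Write $\mu(\varphi)=\int\varphi\,d\mu$, and let $\|\cdot\|_k$ be the $L^2$ Sobolev norm of order $k$. Since $\Gamma$ is irreducible, the action on $X$ has a strong spectral gap (see \cite[p.~285]{KeS}), and therefore mixes exponentially \cite[\S3]{KM2}. That is, there are $\kappa>0$ and $k$ such that
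\begin{equation}\label{mix}
\Big|\int\varphi(gx)\psi(x)\,d\mu(x)-\mu(\varphi)\mu(\psi)\Big|\ll e^{-\kappa\dist(g,e)}\|\varphi\|_k\|\psi\|_k
\end{equation}
for all $g\in G$ and all smooth $\varphi,\psi$.

Call a smooth function $\varphi:X\to[0,1]$ \emph{$M$-regular} if it is $M$-Lipschitz, $\|\varphi\|_k\le M$ and $\mu(\varphi)\ge1/M$. For a finite set $S\subset G$ put
\[
\varphi_S(x):=\frac1{|S|}\sum_{s\in S}\varphi(sx).
\]

\begin{lem}\label{second}
There is $0<\theta_0<1$ such that for all large $N$, every finite $1$-separated set $S$ with $|S|\ge N$, and every $N^{\theta_0}$-regular $\varphi$,
\[
\mu\big\{x:\varphi_S(x)\le\tfrac34\mu(\varphi)\big\}\le N^{-\theta_0}.
\]
\end{lem}

\begin{proof}
By \eqref{packing} there is $\delta>0$ such that each $s\in S$ has at most $N^{1/2}$ elements of $S$ within distance $\delta\log N$. Applying \eqref{mix} to the remaining pairs shows that the variance of $\varphi_S$ is $\ll N^{-1/2}+N^{2\theta_0-\kappa\delta}$. As $\mu(\varphi)\ge N^{-\theta_0}$, Chebyshev's inequality gives the result for small $\theta_0$.
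\end{proof}

For the rest of this section $b_t=\exp(tB)$, where $B\in\fg$ is non-zero and $\R$-diagonalizable. The next lemma is a shadowing statement inside the group.

\begin{lem}\label{shadow}
Let $t_1,\dots,t_{q-1}\ge0$ and $m_1,\dots,m_{q-1}\in B(\eta)$, where $q\eta$ is sufficiently small. Then there exist $e_1,\dots,e_q\in B(Cq\eta)$ such that $e_{i+1}=m_ib_{t_i}e_ib_{-t_i}$ for all $i<q$.
\end{lem}

\begin{proof}
Let $P$ and $H$ be the connected subgroups corresponding to the non-positive and to the positive eigenvalues of $\ad B$. Multiplication $P\times H\to G$ is a diffeomorphism near the identity. For $t\ge0$, conjugation by $b_t$ on $P$, and by $b_{-t}$ on $H$, multiplies the distance from a small element to $e$ by at most a fixed constant.

Put $p_1=e$, and define $p_{i+1}\in P$ and $h_i'\in H$ by
\[
m_i\,b_{t_i}p_ib_{-t_i}=p_{i+1}h_i'.
\]
As long as $b_{t_i}p_ib_{-t_i}$ is near $e$, this is possible with $h_i'\in B(C\eta)$ and $p_{i+1}=m_i'b_{t_i}p_ib_{-t_i}$, where $m_i'\in P\cap B(C\eta)$. So $p_{i+1}$ is a product of at most $q$ elements $b_tm_j'b_{-t}$ with $t\ge0$. Hence it lies in $B(Cq\eta)$, as do its conjugates by all $b_t$ with $t\ge0$, and the induction continues.

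Next put $h_q=e$, and going backwards set $h_i=b_{-t_i}(h_i')^{-1}h_{i+1}b_{t_i}$. In the same way $h_i\in B(Cq\eta)$. The elements $e_i=p_ih_i$ satisfy the required relation.
\end{proof}

Shadowing lets us replace orbits by randomly perturbed ones. These can be treated like walks on an expander \cite{AKS}, and no control of excursions into the cusps is needed.

\begin{lem}\label{walk}
For any $0<\theta<1$ and $D\ge1$ there is $K>0$ with the following property. Let $T$ be large, $\tau=\lceil K\log T\rceil$ and $J\le T$. Let $Y_1,\dots,Y_J\subset X$ be Borel sets whose $T^{-D}$-neighborhoods $Y_j^+$ have measure at most $T^{-\theta}$. Then
\[
\mu\{x: b_{j\tau}x\in Y_j\text{ for at least }J/2\text{ indices }j\}\le T^{-\theta J/4}.
\]
\end{lem}

\begin{proof}
Let $\eta=T^{-D-2}$. Choose a symmetric smooth probability density $\rho$ supported in $B(\eta)$ whose derivatives of order at most $k$ are bounded by $\eta^{-C}$. The operator $A\varphi(x)=\int\varphi(nx)\rho(n)\,dn$ is self-adjoint on $L^2(\mu)$, and $\|A\varphi\|_k\le\eta^{-C}\|\varphi\|_{L^2}$. Put
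\[
\mathcal T_t\varphi(x):=\iint\varphi(nb_tn'x)\rho(n)\rho(n')\,dn\,dn'.
\]
Then $\langle\mathcal T_t\varphi,\psi\rangle=\int A\varphi(b_tx)A\psi(x)\,d\mu(x)$. By \eqref{mix} we can choose $K$ so that for all $t\ge\tau$
\[
|\langle\mathcal T_t\varphi,\psi\rangle-\mu(\varphi)\mu(\psi)|\le T^{-\theta}\|\varphi\|_{L^2}\|\psi\|_{L^2}.
\]
If $M_j$ is multiplication by the indicator of $Y_j^+$, it follows that $\|M_i\mathcal T_tM_j\|\le2T^{-\theta}$.

Fix $j_1<\dots<j_q$ and put $t_i=(j_{i+1}-j_i)\tau$. Since $M_j^2=M_j$,
\begin{equation}\label{chain}
\int M_{j_1}\mathcal T_{t_1}M_{j_2}\cdots\mathcal T_{t_{q-1}}M_{j_q}1\,d\mu\le(2T^{-\theta})^q.
\end{equation}
The left side is the probability that $x_i\in Y_{j_i}^+$ for all $i$. Here $x_1$ has law $\mu$ and $x_{i+1}=n_ib_{t_i}n_i'x_i$, where the $n_i,n_i'$ are independent with density $\rho$.

Condition on the $n_i$ and $n_i'$, and set $n_q'=e$. Apply Lemma \ref{shadow} to the elements $m_i=n_{i+1}'n_i\in B(2\eta)$. The resulting $e_i$ do not depend on $x_1$, so the point $x:=b_{-j_1\tau}e_1^{-1}n_1'x_1$ still has law $\mu$. By induction $n_i'x_i=e_ib_{j_i\tau}x$, and thus $x_i$ is within $T^{-D}$ of $b_{j_i\tau}x$. Consequently the left side of \eqref{chain} is at least
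\[
\mu\{x:b_{j_i\tau}x\in Y_{j_i}\text{ for all }i\}.
\]
Take $q=\lceil J/2\rceil$ and sum over the at most $2^J$ choices of indices.
\end{proof}

\begin{prop}\label{tube}
For any $c_0,D>0$ there are $K,c_1>0$ with the following property. Let $T$ be large, $\tau=\lceil K\log T\rceil$ and $J=\lfloor T/\tau\rfloor$. Let $S_1,\dots,S_J\subset B(D\log T)$ be $1$-separated sets, each with at least $T^{c_0}$ elements. Then for every $T^{c_1}$-regular $\varphi$,
\[
\mu\Big\{x:\frac1J\sum_{j=1}^J\varphi_{S_j}(b_{j\tau}x)\le\tfrac14\mu(\varphi)\Big\}\le e^{-c_1T}.
\]
\end{prop}

\begin{proof}
We may assume $c_0\le1$. Put $\theta=c_0\theta_0$, take $c_1\le\theta$, and let $Y_j=\{\varphi_{S_j}\le\frac12\mu(\varphi)\}$. By \eqref{lip} the function $\varphi_{S_j}$ is $T^{CD+1}$-Lipschitz. So there is $D'$, depending only on $D$, such that $\varphi_{S_j}\le\frac34\mu(\varphi)$ on the $T^{-D'}$-neighborhood of $Y_j$. By Lemma \ref{second} this neighborhood has measure at most $T^{-\theta}$.

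Every $x$ in the set to be estimated satisfies $b_{j\tau}x\in Y_j$ for at least half of the indices. Lemma \ref{walk} bounds the measure of this set by $T^{-\theta J/4}$, which is at most $e^{-\theta T/8K}$ for large $T$.
\end{proof}

\section{The main measure estimate}\label{estimate}

\begin{prop}\label{key}
Let $F\subset G$ be abundant. Then there exist $0<c<1$ and, for every large integer $T$, a finitely supported probability measure $m_T$ on $F\cap B(T)$, such that every $T^c$-regular $\varphi$ satisfies
\[
\mu\Big\{x:\int\varphi(gx)\,dm_T(g)\le\tfrac1{16}\mu(\varphi)\Big\}\le e^{-cT}.
\]
\end{prop}

The point is that $c$ does not depend on $\varphi$.

\begin{proof}
After rescaling $T$, it is enough to find such a measure on $F\cap B(CT)$.

Under (A1), let $m_T$ be uniform on a largest $1$-separated subset of $F\cap B(T)$, and use Lemma \ref{second}.

Under (A2), apply Proposition \ref{tube} with $b_t=a_t$ and with $2D$ in place of $D$. Take $S_j$ to be a $1$-separated subset of $B(2D\log T)$ with at least $T^{c_0}$ elements and $S_ja_{T+j\tau}\subset F$. Let $m_T$ be the average of the uniform measures on the sets $S_ja_{T+j\tau}$. The estimate follows because $a_T$ preserves $\mu$.

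\smallskip
Now assume (A3). Choose a non-zero weight $\chi$ of $\ad\fa$ in $\fg$ and a weight vector $E\ne0$, and put $u(\xi)=\exp(\xi E)$. Choose a basis $A,B$ of $\fa$ with $\chi(A)=\log2$ and $\chi(B)=0$, and let $a_n=\exp(nA)$, $b_t=\exp(tB)$. Then
\begin{equation}\label{comm}
a_nu(\xi)=u(2^n\xi)a_n,\qquad b_tu(\xi)=u(\xi)b_t.
\end{equation}
Fix $v_0$ so deep in the cone that $Tv_0+nA+tB$ lies in the cone and has length comparable to $T$ whenever $0\le n,t\le T$. After increasing $D$, we find $z_{n,t}\in B(D\log T)$ such that
\[
z_{n,t}\,b_t\,a_n\exp(Tv_0)\in F\qquad(0\le n,t\le T).
\]
The factor $\exp(Tv_0)$ preserves $\mu$, so we omit it.

Let $N=\lceil\sqrt T\,\rceil$ and $\ell=8\lceil K_1\log T\rceil$. Since $E$ is nilpotent, \eqref{norm} and \eqref{lip} let us choose the constant $K_1$ so that, for large $T$:
\begin{itemize}
\item[(i)] $2^{\ell/8}\ge N$;
\item[(ii)] $\dist\big(z\,u(\xi)z^{-1},e\big)\ge1$ if $z\in B(D\log T)$ and $|\xi|\ge2^{\ell/4}$;
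\item[(iii)] $\dist\big(z\,u(\xi)y,zy\big)\le T^{-3}$ if $z\in B(D\log T)$, $|\xi|\le2^{-\ell/2}$ and $y\in X$.
\end{itemize}
There is a constant $D_1$ such that $z\,u(\xi)\in B(D_1\log T)$ for all such $z$ and all $|\xi|\le2^{\ell/2}$. Take $\tau$, $J$ and $c_1$ from Proposition \ref{tube}, applied with $1/2$ and $D_1$ in place of $c_0$ and $D$. Put $I=\lfloor T/\ell\rfloor$ and $n_i=i\ell+\ell/2$ for $0\le i<I$.

Let $m_T$ be the uniform distribution on the family $z_{n_i,j\tau}b_{j\tau}a_{n_i}$, where $0\le i<I$ and $1\le j\le J$. Let $\varphi$ be $T^c$-regular with $c\le c_1$ and $c<1$. Then
\[
\int\varphi(gx)\,dm_T(g)=\frac1I\sum_{i<I}\Phi_i(a_{n_i}x),\quad\text{where}\quad\Phi_i(y):=\frac1J\sum_{j=1}^J\varphi(z_{n_i,j\tau}b_{j\tau}y).
\]
Consider the set of digits $\Xi=2^{-\ell}\Z\cap[0,1)$, and define
\[
\Xi_i(y):=\big\{\zeta\in\Xi:\Phi_i\big(u(2^{\ell/2}\zeta)y\big)\le\tfrac14\mu(\varphi)\big\}.
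\]
Call $y$ \emph{$i$-rich} if $|\Xi_i(y)|\ge2^{7\ell/8}$.

\begin{claim}\label{rich}
The set of $i$-rich points has measure at most $e^{-c_1T/2}$.
\end{claim}

\begin{proof}
If $y$ is $i$-rich, list $\Xi_i(y)$ in increasing order and keep every $2^{3\ell/4}$-th element. By (i), this yields a $2^{-\ell/4}$-separated set $\Xi'\subset\Xi_i(y)$ with $N$ elements.

Now fix any $2^{-\ell/4}$-separated set $\Xi'\subset\Xi$ with $N$ elements, and put
\[
S_j=\{z_{n_i,j\tau}u(2^{\ell/2}\zeta):\zeta\in\Xi'\}.
\]
These sets lie in $B(D_1\log T)$, and they are $1$-separated by (ii). Suppose that $\Xi'\subset\Xi_i(y)$. Averaging over $\zeta\in\Xi'$, and using that $b_t$ commutes with $u(\xi)$, we get
\[
\frac1J\sum_{j=1}^J\varphi_{S_j}(b_{j\tau}y)\le\tfrac14\mu(\varphi).
\]
By Proposition \ref{tube}, the set of such $y$ has measure at most $e^{-c_1T}$. There are at most $2^{\ell N}=e^{o(T)}$ choices of $\Xi'$, and the claim follows.
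\end{proof}

Let $Y$ be the set whose measure we have to bound. By invariance, $\mu(Y)$ is the probability that $u(\xi)x\in Y$, where $x$ has law $\mu$ and $\xi$ is independent and uniform in $[0,1)$. Expand $\xi=\sum_{i\ge0}2^{-i\ell}\zeta_i$ with $\zeta_i\in\Xi$, and put
\[
y_i:=a_{n_i}u\Big(\sum_{i'<i}2^{-i'\ell}\zeta_{i'}\Big)x.
\]
By \eqref{comm} we have $a_{n_i}u(\xi)x=u(\xi')u(2^{\ell/2}\zeta_i)y_i$ with $0\le\xi'\le2^{-\ell/2}$. So \eqref{comm} and (iii) give
\[
\big|\Phi_i(a_{n_i}u(\xi)x)-\Phi_i\big(u(2^{\ell/2}\zeta_i)y_i\big)\big|\le T^{-2}\le\tfrac18\mu(\varphi).
\]
If $u(\xi)x\in Y$, then $\Phi_i(a_{n_i}u(\xi)x)\le\frac18\mu(\varphi)$ for at least half of the indices $i$. For those indices $\zeta_i\in\Xi_i(y_i)$.

Each $y_i$ has law $\mu$. By Claim \ref{rich}, the probability that $y_i$ is $i$-rich for some $i$ is at most $Ie^{-c_1T/2}$. Also, $y_i$ depends only on $x$ and the earlier digits. Given these, the event that $y_i$ is not $i$-rich and $\zeta_i\in\Xi_i(y_i)$ has probability at most $2^{-\ell/8}$. Therefore
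\[
\mu(Y)\le Ie^{-c_1T/2}+2^I\,2^{-\ell I/16},
\]
which is at most $e^{-cT}$ for a suitable $c$ and all large $T$.
\end{proof}

\section{Semigroups which are not abundant}\label{structure}

For an $\R$-diagonalizable one-parameter subgroup $\{a_t\}$, let $P_\pm$ be the group of those $p\in G$ for which $a_tpa_{-t}$ stays bounded as $t\to\pm\infty$.

\begin{prop}\label{classify}
Let $F$ be a subgroup or a compactly generated subsemigroup of $G$ which is neither bounded nor abundant. Then there exist a non-trivial $\R$-diagonalizable subgroup $\{a_t\}$, a nilpotent element $V\in\fg$ commuting with it, a finite set $Q_0\subset G$ and compact sets $Q_\pm\subset P_\pm$ such that, with $g_t=a_t\exp(tV)$,
\begin{equation}\label{linear}
F\subset Q_0\big(Q_+\{g_t:t\ge0\}\cup Q_-\{g_t:t\le0\}\big).
\end{equation}
\end{prop}

A matrix is \emph{elliptic} if it generates a relatively compact group. We need the following well-known fact.

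\begin{lem}\label{elliptic}
A closed subsemigroup $\Lambda$ of $\GL_d(\R)$ consisting of elliptic elements is a compact group.
\end{lem}

\begin{proof}
The inverse of an elliptic element is a limit of its positive powers, so $\Lambda$ is a group. Its identity component $\Lambda^\circ$ has no closed subgroup isomorphic to $\R$, and so is compact by Iwasawa's theorem. Compact linear groups are algebraic. Hence the quotient by $\Lambda^\circ$ of its normalizer is linear, and $\Lambda/\Lambda^\circ$ is a discrete torsion group of matrices. By the Jordan--Schur theorem it has an abelian subgroup of finite index. That subgroup is diagonalizable over $\mathbb C$ with eigenvalues of modulus one, so it is bounded and therefore finite.
\end{proof}

\begin{proof}[Proof of Proposition \ref{classify}]
The Zariski closure of $F$ in $\GL_d(\R)$ is a group. Let $L\subset G$ be its identity component in the usual topology, and let $F^\circ=F\cap L$. The cosets of $L$ that meet $F$ form a finite group. Choose representatives $R\subset F$ for them. Then $F\subset R^{-1}F^\circ$. Hence $F^\circ$ is unbounded and is Zariski dense in $L$. We take $Q_0=R^{-1}$.

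\smallskip\noindent
\textbf{Step 1.} \emph{No element of $F^\circ$ has an eigenvalue of modulus greater than one on $\Lie(L)$.}

Suppose that $g\in F^\circ$ has such an eigenvalue. Write $\fg=\fp\oplus\fh$, where the eigenvalues of $\Ad g$ have modulus at most one on $\fp$ and greater than one on $\fh$. The logarithm of the hyperbolic part of $g$ lies in $\fp$ and acts invertibly on $\fh$, so $\fp$ is its own normalizer. As $\Lie(L)\not\subset\fp$, the group $L$ does not fix the point $\fp$ of the Grassmannian of $\fg$.

Let $\Omega$ be the Zariski open set of complements to $\fh$. Viewing them as graphs over $\fp$, we see that $g^{-n}$ converges to the constant map $\fp$ uniformly on compact subsets of $\Omega$. By Zariski density there is $h\in F^\circ$ with $h^{-1}\fp\in\Omega\smallsetminus\{\fp\}$. Choose a compact neighborhood $O\subset\Omega$ of $\fp$ with $h^{-1}O\subset\Omega\smallsetminus O$. Put $O'=O\cup h^{-1}O$, and choose $n$ with $g^{-n}O'\subset O$.

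The inverses of $g^n$ and $g^nh$ map $O'$ into disjoint subsets of itself. So for distinct words $f,f'$ of length $q$ in these two elements, the sets $f^{-1}O'$ and $f'^{-1}O'$ are disjoint. Fix $\delta$ with $B(\delta)\fp\subset O$. If $f'f^{-1}\in B(\delta)$, then $f^{-1}\fp\in f'^{-1}O$, which is impossible. Thus $F\cap B(Cq)$ contains $2^q$ elements which are $\delta$-separated. This gives (A1), a contradiction.

\smallskip\noindent
\textbf{Step 2.} \emph{Coordinates on $F^\circ$.}

Consider the action of $L$ on the semisimple quotient of $\Lie(L)$. It is completely reducible, so $F^\circ$ spans a semisimple algebra of operators, on which the trace form is non-degenerate. By Step 1 the traces of elements of $F^\circ$ are bounded. Hence $F^\circ$ acts by a bounded set of operators of determinant one. Its closure is a compact group, which is algebraic and so contains the image of $L$. Thus the semisimple part of $L$ is compact, and the Levi decomposition has the form
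\[
L=(M\times A)\ltimes N,
\]
with $M$ compact, $A$ connected and $\R$-diagonalizable, and $N$ unipotent.

Let $\sigma:L\to\Lie(A)$ be the logarithm of the projection to $A$, and let $\fa$ be the linear span of $\sigma(F^\circ)$. By Step 1, every weight of $\fa$ in $\Lie(N)$ is non-positive on $\sigma(F^\circ)$. Call $f\in F^\circ$ \emph{contracting} if all the non-zero weights are negative at $\sigma(f)$. Let $g\in F^\circ$ be a product of elements whose images under $\sigma$ form a basis of $\fa$ (if $\fa=0$, any element will do). Then $g$ is contracting, and so is $fg$ for every $f\in F^\circ$. Also $\sigma(g)\ne0$ unless $\fa=0$.

It follows that $N=N^-\rtimes N_0$, where $N_0$ centralizes $\fa$ and $N^-$ corresponds to the non-zero weights. Put $W=M\ltimes N_0$. Then $F^\circ$ lies in the closed group $N^-\rtimes(W\times\exp\fa)$. We write the elements of this group as
\[
f=n(f)\,w(f)\exp\sigma(f),\qquad n(f)\in N^-,\quad w(f)\in W.
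\]
The maps $w$ and $\sigma$ are homomorphisms.

Let $|\cdot|$ be the word length on $W$ with respect to a compact symmetric neighborhood of $e$. In a suitable basis, $W$ consists of block upper triangular matrices with orthogonal diagonal blocks. Hence
\begin{equation}\label{poly}
\|w\|\ll(1+|w|)^d\qquad(w\in W).
\end{equation}
The same bound holds in $N^-$ for its own word length. We will also use that
\begin{equation}\label{bounded}
\begin{gathered}
n(\cdot)\text{ is bounded on the semigroup generated by}\\
\text{any finite set of contracting elements.}
\end{gathered}
\end{equation}
Indeed, $n(f_1\cdots f_q)$ is the product over $j$ of the conjugates of $n(f_j)$ by the $(W\times\exp\fa)$-component of $f_1\cdots f_{j-1}$. By \eqref{poly}, the $j$-th of these conjugates is exponentially close to $e$.

\smallskip\noindent
\textbf{Step 3.} \emph{The space $\fa$ is one-dimensional.}

If $\dim\fa\ge2$, choose a contracting element $h$ with $\sigma(h)$ independent of $\sigma(g)$. By \eqref{poly} and \eqref{bounded}, $g^ih^j$ is the product of a matrix of norm $\ll(i+j)^d$ and $\exp(i\sigma(g)+j\sigma(h))$. This gives (A3).

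If $\fa=0$, then $F^\circ\subset W$. By Lemma \ref{elliptic} the closure of $F^\circ$ contains a non-elliptic element $\lambda\in W$. Its unipotent part is non-trivial, so $q\ll\|\lambda^q\|\ll q^d$. Therefore, for a suitable $q_0$, the elements $\lambda^{q_0q}$ with $1\le q\le e^T$ are $3$-separated and lie in $B(CT)$. Approximating them by elements of $F$ gives (A1).

Both cases contradict our assumption.

\smallskip\noindent
\textbf{Step 4.} \emph{The component in $W$.}

Put $a_t=\exp(t\sigma(g))$ and write $\sigma(f)=\beta(f)\sigma(g)$. The elements of $F^+:=\{f\in F^\circ:\beta(f)>0\}$ are contracting. Let $V_f$ be the logarithm of the unipotent part of $w(f)$, and put $V=V_g$. The semisimple part of $w(f)$ is elliptic.

We first show that the following cannot happen:
\begin{itemize}
\item[($*$)] there is a sequence $h_1,h_2,\dots$ in a finite subset of $F^+$ such that, with $f_q=h_q\cdots h_1$ and $k_q=\lfloor\beta(f_q)\rfloor$, the elements $w_q=w(f_q)w(g)^{-k_q}$ satisfy $\|w_q\|\gg q$.
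\end{itemize}
Suppose it does. Then $|w_q|\gg q^{1/d}$ for large $q$, by \eqref{poly}. Also $|w_{q+1}|=|w_q|+O(1)$, since $w_{q+1}$ is obtained from $w_q$ by bounded multiplications on the left and on the right.

Let $t$ be a large integer, and consider the elements $f_qg^{t-k_q}\in F$ for $q\le\delta t$, with $\delta>0$ small and fixed. By \eqref{poly} and \eqref{bounded} they lie in $B(C\log t)a_t$. If two of them, with indices $q$ and $q'$, are within distance $1$, then $w_{q'}w_q^{-1}$ is bounded, and so $|w_{q'}|=|w_q|+O(1)$. Hence $\gg t^{1/d}$ of them form a $1$-separated set. This gives (A2), a contradiction.

Next we show that $V_h=\beta(h)V$ for every $h\in F^+$. Take all $h_i$ equal to $h$. Up to bounded factors on both sides, $w_q$ is then equal to $\exp(qV_h)\exp(-q\beta(h)V)$. This is a polynomial in $q$ whose derivative at zero is $V_h-\beta(h)V$. If that derivative were non-zero, we would have ($*$).

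Consequently $V$ commutes with $w(F^+)$. It commutes with $w(F^\circ)$ as well, because $fg^j\in F^+$ for $f\in F^\circ$ and large $j$. So
\[
\psi(f):=w(f)\exp(-\beta(f)V)
\]
is a homomorphism on $F^\circ$, and its values on $F^+$ are elliptic. The closure $\Lambda$ of $\psi(F^+)$ is therefore a group, and it contains $\psi(F^\circ)$.

We claim that $\Lambda$ is compact. If it is not, Lemma \ref{elliptic} provides a non-elliptic $\lambda\in\Lambda$, and $\|\lambda^q\|\gg q$. Let $O$ be a bounded open neighborhood of $e$ in $\Lambda$. By density and compactness there is a finite subset of $F^+$ such that, for each $o\in\overline O$, some $h$ in this subset satisfies $\lambda o\,\psi(h)^{-1}\in O$. Starting from $o_0=e$, choose $h_q$ in this subset so that $o_q:=\lambda o_{q-1}\psi(h_q)^{-1}\in O$. Then $\psi(f_q)=o_q^{-1}\lambda^q$. As $\psi(g)$ is elliptic, $w_q$ equals $\lambda^q$ up to bounded factors on both sides. This is ($*$), so the claim holds.

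With $g_t=a_t\exp(tV)$ we have now shown that
\[
f=n(f)\,\psi(f)\,g_{\beta(f)}\qquad(f\in F^\circ),
\]
where $\psi(f)$ lies in the compact group $\Lambda$, which commutes with $a_t$ and $V$.

\smallskip\noindent
\textbf{Step 5.} \emph{The component in $N^-$.}

If $\beta$ takes a negative value on $F^\circ$, then all the weights of $\fa$ in $\Lie(N)$ vanish and $N^-$ is trivial. In that case \eqref{linear} holds with $Q_\pm=\Lambda$. This covers all subgroups $F$.

So let $\beta\ge0$ on $F^\circ$, and let $F$ be generated by a compact set. Since $N^-\Lambda\subset P_+$, it remains to prove that $n(F^\circ)$ is bounded. Write $f\in F^\circ$ as a product $\omega_q\cdots\omega_1$ of generators. Put $f_0=e$ and
\[
f_j=r_j\omega_j\cdots\omega_1\in F^\circ\qquad(1\le j\le q),
\]
where $r_j\in R\cup\{e\}$ and $r_0=r_q=e$. The steps $f_{j+1}f_j^{-1}$ are uniformly bounded.

For each $r\in R\cup\{e\}$ choose $r'\in R$ with $rr'\in L$. If $i<j$, then $f_jf_i^{-1}r_ir_i'=r_j\omega_j\cdots\omega_{i+1}r_i'$ belongs to $F^\circ$. Therefore
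\begin{equation}\label{blocks}
f_jf_i^{-1}\in F^\circ R'\qquad\text{and}\qquad\beta(f_j)\ge\beta(f_i)-C,
\end{equation}
where $R'$ is the finite set of the elements $(rr')^{-1}$.

We claim that each set $F_b=\{f\in F^\circ:\beta(f)\le b\}$ is bounded. For $f\in F_b$, \eqref{blocks} shows that $0\le\beta(f_j)\le b+C$ for all $j$. So $f_j=z_jn_j$, where $n_j\in N^-$ and $z_j$ lies in a fixed compact set. The elements $n_{j+1}n_j^{-1}$ are bounded, and hence the word length of $n_j$ changes by $O(1)$ at each step. If $F_b$ is unbounded, this length can be made to reach any prescribed value $\rho$. We can then choose $\gg\rho$ indices for which the lengths are at most $\rho$ and differ pairwise by a large constant. The corresponding $f_j$ are $1$-separated and have norm $\ll\rho^d$. This gives (A1), so the claim holds.

Finally, take any $f\in F^\circ$, and cut the sequence $(f_j)$ each time $\beta$ has increased by at least $1$ since the previous cut. This gives $f=\gamma_p\cdots\gamma_1$, where $\beta(\gamma_i)\ge1$ for $i<p$ and $\beta(\gamma_p)\ge-C$. By \eqref{blocks} and the claim, all the $\gamma_i$ lie in a fixed compact set. Now $n(f)$ is the product of the conjugates of the $n(\gamma_i)$ by elements of $\Lambda g_{t_i}$, where $t_i\ge p-i-C$. These conjugates approach $e$ exponentially in $p-i$, so $n(f)$ is bounded.
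\end{proof}

\section{Linear growth and full dimension}\label{full}

The next statement is a variant of the results of \cite{KM1,K,AGK}. We include a short proof in the form that we need. It uses Marstrand's slicing theorem \cite[Lemma 1.4]{KM1}: if a subset of $\R^a\times\R^b$ has fibers of dimension at least $\alpha$ over a subset of $\R^a$ of dimension $\alpha'$, then its dimension is at least $\alpha+\alpha'$.

\begin{prop}\label{lower}
If $F\subset G$ satisfies \eqref{linear}, then $\dim\ND(F)=\dim X$.
\end{prop}

\begin{proof}
The nilpotent operator $\ad V$ preserves each weight space of $\{a_t\}$ and annihilates a non-zero vector in it. The weights are symmetric about zero. So there are $t_0>0$ and non-zero $v_\pm\in\fg$ such that $g:=g_{t_0}$ satisfies $\Ad(g^{\pm1})v_\pm=2v_\pm$, and $v_\pm\notin\Lie(P_\pm)$. After enlarging $Q_\pm$ inside $P_\pm$, we may assume that
\[
F\subset Q_0\big(Q_+\{g^n:n\ge0\}\cup Q_-\{g^{-n}:n\ge0\}\big).
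\]
Fix $z\in X$ and put $Z_\pm=Q_\pm^{-1}Q_0^{-1}z$. Let $E_\pm$ be the set of $x$ with $\liminf_{n\to\infty}\dist(g^{\pm n}x,Z_\pm)>0$. For $x\in E_+\cap E_-$, the orbit $Fx$ lies in the union of a set whose closure misses $z$ and a compact set of measure zero. Thus $E_+\cap E_-\subset\ND(F)$.

We show that, for every $x\in X$ and every interval, the set of $s$ in that interval with $\exp(sv_+)x\in E_+$ has dimension one. The set $Z_+$ is covered by finitely many small compact discs in $P_+$-orbits, and these discs are transversal to the flow $\exp(sv_+)$. Hence there is $C$ such that, for all $y\in X$ and all small $\vre$, the set
\[
\{s\in[0,1]:\dist(\exp(sv_+)y,Z_+)<\vre\}
\]
is covered by $C$ intervals of length $C\vre$.

Take a large integer $k$ and put $\vre=2^{-2k}/C$. Divide a dyadic interval of length $2^{-jk}$ into $2^k$ equal parts. Discard those containing a point $s$ for which $g^n\exp(sv_+)x=\exp(2^nsv_+)g^nx$ is within $\vre$ of $Z_+$ for some $(j-1)k<n\le jk$. At most $3Ck$ parts are discarded. Iterating, we obtain in any interval a Cantor set of dimension at least $\log(2^k-3Ck)/\log2^k$ on which $\exp(sv_+)x\in E_+$. This number tends to one as $k\to\infty$.

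The same holds for $v_-$ and $E_-$. Moreover $E_+$ is invariant under $\exp(sv_-)$, because $g$ contracts $v_-$. Choose local coordinates
\[
(y,s_+,s_-)\mapsto\exp(s_-v_-)\exp(s_+v_+)y,
\]
where $y$ runs over a small transversal of codimension two. For every $y$, a one-dimensional set of values of $s_+$ gives points of $E_+$, whatever $s_-$ is. For each such $s_+$, a one-dimensional set of values of $s_-$ gives points of $E_-$. Two applications of the slicing theorem complete the proof.
\end{proof}

\section{Proposition \ref{key} $\Rightarrow$ Theorem \ref{effective} $\Rightarrow$ Theorem \ref{main} $\Rightarrow$ applications}\label{proofs}

\begin{proof}[Proof of Theorem \ref{effective}]
Let $c$ and $m_T$ be as in Proposition \ref{key}. For a $T^c$-regular function $\varphi$ put
\[
\cE_T(\varphi):=\Big\{x:\int\varphi(gx)\,dm_T(g)\le\tfrac1{32}\mu(\varphi)\Big\}.
\]
By \eqref{lip} there is $C_1$ such that, for large $T$, the integral is at most $\frac1{16}\mu(\varphi)$ throughout the $e^{-C_1T}$-neighborhood of $\cE_T(\varphi)$. Hence
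\begin{equation}\label{nbhd}
\mu\big(B(e^{-C_1T})\,\cE_T(\varphi)\big)\le e^{-cT}.
\end{equation}
Comparing volumes, we see that for compact $Q\subset X$ and large $T$ the set $\cE_T(\varphi)\cap Q$ is covered by $\ll e^{(C_1\dim X-c)T}$ balls of radius $e^{-C_1T}$.

Given $U$, fix a non-zero smooth function $\varphi:X\to[0,1]$ with compact support in $U$. Then $E(F,U)\subset\cE_T(\varphi)$ for all large $T$. So $E(F,U)\cap Q$ has upper box dimension at most $\dim X-c/C_1$. Taking a countable base of open sets gives the bound for the packing dimension of $\ND(F)$.

To construct $\cE$, let $r=T^{-c'}/2$ with $c'>0$ small. Take a maximal $r$-separated set among the points with injectivity radius at least $r$. It has $\ll r^{-\dim X}$ elements, and the $r$-ball around each of them supports a $T^c$-regular function. Let $\mathcal F_T$ consist of these functions, together with those among $\varphi_1,\dots,\varphi_T$ which are $T^c$-regular. Here $(\varphi_n)$ is a fixed sequence of non-zero smooth compactly supported functions $X\to[0,1]$, uniformly dense among the continuous ones with compact support. Put
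\[
\cE:=\limsup_{T\to\infty}\ \bigcup_{\varphi\in\mathcal F_T}\cE_T(\varphi).
\]
Since $|\mathcal F_T|\le T^C$, the covers found above show that $\codim\cE\ge c/C_1$. If $x\notin\cE$ and $T$ is large, then $(F\cap B(T))x$ meets all of the $r$-balls. This gives the asserted density, after decreasing the exponent. For later use, note also that
\begin{equation}\label{minor}
\liminf_{T\to\infty}\int\varphi_n(gx)\,dm_T(g)\ge\tfrac1{32}\mu(\varphi_n)\qquad\text{for all $x\notin\cE$ and all $n$}.\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $F$ is abundant. Then $N_F(T)/T\to\infty$. This is clear under (A1). Under (A2) or (A3), let $t$ or $v$ run over a grid of mesh $C\log T$. We get $N_F(T)\gg T^{1+c_0}/\log T$ in the first case and $N_F(T)\gg(T/\log T)^2$ in the second. By Theorem \ref{effective}, $\dim\ND(F)<\dim X$.

If $F$ is bounded, its closure is a compact group and no orbit is dense. In the remaining case Proposition \ref{classify} applies. It gives $F\subset Q\{g_1^n:n\in\Z\}$ with $Q$ compact and $g_1$ not quasiunipotent, and Proposition \ref{lower} gives $\dim\ND(F)=\dim X$. Finally, by \eqref{norm} and \eqref{packing}, any set contained in $Q\{g^n:n\in\Z\}$, with $g$ trivial or not quasiunipotent, has growth $O(T)$.
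\end{proof}

\begin{proof}[Proof of Corollary \ref{measures}]
By the preceding proof $F$ is abundant. Let $F'$ be a countable dense subgroup of $F$. The set $\cE'=F'\cE$ has positive codimension. Let $\nu$ be an $F$-invariant probability measure, and let $\nu'$ be its restriction to $X\smallsetminus\cE'$. Then $\nu'$ is invariant under $F'$, and hence under $F$. Integrating \eqref{minor} and using Fatou's lemma, we get\[
\nu'(\varphi_n)\ge\tfrac1{32}\,\nu'(X)\,\mu(\varphi_n)\qquad\text{for all }n.
\]
So $\nu\ge\frac1{32}\nu'(X)\mu$. If $\nu$ is singular with respect to $\mu$, this forces $\nu'=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dirichlet}]
We may assume that $\mathcal W$ is a segment. Let $X$ be the space of unimodular lattices in $\R^{m+n}$, and put
\[
g_t^{\mathbf w}=\diag(e^{i_1t},\dots,e^{i_mt},e^{-j_1t},\dots,e^{-j_nt}),\qquad h_s=\begin{bmatrix}I_m&s\\0&I_n\end{bmatrix}.
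\]
The semigroup $F=\{g_t^{\mathbf w}:t>0,\ \mathbf w\in\mathcal W\}$ satisfies (A3). Fix $\vre<1$ and $N_0$, and let $\mathbf D$ be the corresponding set of matrices. Let $U_\vre$ be the set of lattices with no non-zero vector of supremum norm at most $\vre$. It is open and contains $\Z^{m+n}$. System \eqref{dir} is solvable exactly when $g^{\mathbf w}_{\log N}h_s\Z^{m+n}\notin U_\vre$.

Fix $\mathbf w_0\in\mathcal W$ and a non-zero smooth function $\varphi:X\to[0,1]$ with compact support in $U_\vre$. Since $\mathcal W$ is convex, for $s\in\mathbf D$, $t\ge\log N_0$ and all large $T$ we have
\[
g_t^{\mathbf w_0}h_s\Z^{m+n}\in E(F,U_\vre)\subset\cE_T(\varphi).
\]
By \eqref{nbhd} and smoothing, there is a function $\psi_T:X\to[0,1]$ with $\mu(\psi_T)\le e^{-cT}$ which equals $1$ on the $\frac13e^{-C_1T}$-neighborhood of $\cE_T(\varphi)$. Its derivatives of any fixed order are bounded by $e^{CT}$.

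We now use effective equidistribution \cite[Theorem 1.3]{KM3}, in the form given in \cite[Theorem 7.1]{KMi1}. There are $\lambda>0$ and $k$ such that, for every compactly supported smooth function $f$ on the space of matrices, every smooth $\psi$ and all large $t$,
\[
\Big|\int f(s)\,\psi(g_t^{\mathbf w_0}h_s\Z^{m+n})\,ds-\mu(\psi)\int f\Big|\ll_f e^{-\lambda t}\max\big(\|\psi\|_{C^1},\|\psi\|_k\big).
\]
Take $\psi=\psi_T$ and $t=KT$, with $K$ so large that the error is $\ll_f e^{-cT}$. By \eqref{lip} there is $C_2$ such that $\psi_T(g_{KT}^{\mathbf w_0}h_s\Z^{m+n})=1$ whenever $s$ is within $e^{-C_2T}$ of $\mathbf D$. So the $e^{-C_2T}$-neighborhood of a bounded part of $\mathbf D$ has Lebesgue measure $\ll e^{-cT}$. Hence $\dim\mathbf D\le mn-c/C_2$.

The constants $c$ and $C_2$ do not depend on $\vre$ or $N_0$. Taking a countable union over these parameters finishes the proof.
\end{proof}

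\section{Concluding remarks}\label{remarks}

\subsection{The size of the gap}
The codimension obtained here depends on the rate in \eqref{mix} and is far from optimal. In the situations covered by \cite{R,BQ}, the set $\ND(F)$ lies in a countable union of proper submanifolds. It is natural to ask whether $\codim\ND(F)\ge1$ always holds in case (2) of Theorem \ref{main}. Our method does not reach this.

\subsection{Semigroups which are not compactly generated}
Compact generation was used only in Step 5 of \S\ref{structure}. For an arbitrary subsemigroup, the one case left open is that of a non-abundant $F$ for which $n(F^\circ)$ is unbounded. A model example in $\SL_2(\R)$ is the semigroup generated by $a$ and the elements $u(s_k)a^k$, where $a$ contracts the unipotent group $\{u(s)\}$ and $s_k\to\infty$ very slowly. It has superlinear growth, although each of its finitely generated subsemigroups has linear growth. We do not know whether $\ND(F)$ has full dimension for it.

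\subsection{Reducible lattices and other groups}
Irreducibility enters only through \eqref{mix}. For a product of irreducible quotients, $\ND(F)$ has full dimension as soon as the projection of $F$ to one factor has linear growth. In view of \cite{Ma}, one may expect this to be the only obstruction to a uniform drop, and may look for a similar criterion for general Lie groups. Proving this would require a version of Proposition \ref{key} for products in which the exponent is still independent of the test function.

\end{document}
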